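\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\val}{\operatorname{val}}
\newcommand{\uc}{\textsf{Unique Coverage}}
\newcommand{\lc}{\textsf{Label Cover}}

\title{Hardness of Unique Coverage: The Approximation Threshold is $\ln n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the Unique Coverage problem one is given a family of subsets of $n$ elements, and must select a subfamily covering as many elements as possible exactly once. Random sampling gives a logarithmic approximation. Demaine, Feige, Hajiaghayi and Salavatipour (2006) showed this to be optimal up to a constant under a hypothesis about bipartite independent sets. The best lower bound from a standard assumption, due to Guruswami and Lee (2016), is $\log^{1-\eps}n$ unless NP has quasipolynomial time algorithms. We prove that approximating Unique Coverage within $(1-\eps)\ln n$ is NP-hard for every $\eps>0$. This settles its approximability, including the leading constant.

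\smallskip
We also show that the threshold is $(1\pm o(1))\ln B$ when sets have size at most $B$, and $(1\pm o(1))\ln k$ when each element lies in at most $k$ sets. In the latter case it becomes $(1\pm o(1))(1-\alpha)\ln k$ if all but a $k^{-\alpha}$ fraction of the elements can be covered uniquely. The results extend to objectives giving partial credit for multiply covered elements. Our reductions build on the multi-scale test used by Guruswami and Saket for learning from label proportions.
\end{abstract}

\section{Introduction}

Many selection problems reward a single hit and punish a collision. A radio receiver, for example, decodes a message only when exactly one transmitter in its range is active. The \uc{} problem of Demaine, Feige, Hajiaghayi and Salavatipour~\cite{DFHS} isolates this difficulty. Its input is a family of sets whose union is a universe of $n$ elements. The \emph{value} of a subfamily is the fraction of elements lying in exactly one of its sets, and the value of the instance is the maximum over all subfamilies. The problem arises in wireless network design, radio broadcast and envy-free pricing~\cite{DFHS}. When every element has \emph{frequency} at most $k$, meaning that it lies in at most $k$ sets, it is also known as $1$-in-$k$ Hitting Set.

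Sampling sets at a well chosen rate achieves value $\Omega(1/\log n)$ on every instance~\cite{CW,DFHS}. Whether one can do better has been studied for two decades. A matching $\Omega(\log n)$ hardness factor was obtained in~\cite{DFHS}, but only from an unproven hypothesis on balanced bipartite independent sets. Guruswami and Lee~\cite{GL} proved a factor of $\log^{1-\eps}n$ assuming that NP has no quasipolynomial time algorithms. For Set Cover, in contrast, the threshold is known to be exactly $\ln n$ unless $\mathrm{P}=\mathrm{NP}$~\cite{Feige,DS}. This leaves the following question.

\smallskip\noindent
\emph{Is it NP-hard to approximate \uc{} within a logarithmic factor, and if so, with what constant?}

\smallskip\noindent
Our main result, proved in Sec.~\ref{sec:main}, answers both parts.

\begin{theorem}\label{thm:1}
For every constant $\eps>0$ it is NP-hard to decide whether a \uc{} instance with $n$ elements and at most $n$ sets has value at least $1-\eps$ or at most $(1+\eps)/\ln n$. Hence, for every $\eps>0$, approximation within $(1-\eps)\ln n$ is NP-hard.
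\end{theorem}

Better ratios are available on sparse instances: $O(\log k)$ for frequency $k$, and $O(\log B)$ for sets of size at most $B$~\cite{DFHS}. Our second result (Sec.~\ref{sec:bounded}) gives the exact constant in both cases.

\begin{theorem}\label{thm:2}
For every $\eps>0$ and every sufficiently large constant $B$, it is NP-hard to decide whether an instance whose set sizes and frequencies are at most $B$ has value at least $1-\eps$ or at most $(1+\eps)/\ln B$.
\end{theorem}

The imperfect completeness in these theorems is necessary, because value $1/e$ can be achieved efficiently on instances of value $1$~\cite{GT}. In Sec.~\ref{sec:almost} we determine how the threshold moves as the value approaches $1$.

\begin{theorem}\label{thm:3}
For every $\alpha\in(0,1)$, $\eps>0$ and every sufficiently large constant $k$, it is NP-hard to decide whether an instance of frequency at most $k$ has value at least $1-k^{-\alpha}$ or at most $\frac{1+\eps}{(1-\alpha)\ln k}$.
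\end{theorem}

The wireless application in~\cite{DFHS} leads to a more general \emph{low-coverage} objective, in which an element covered $j$ times earns a reward $s(j)$. We call $s$ a \emph{reward sequence} if
\[
s(0)=0,\qquad 1=s(1)\ge s(2)\ge\dots\ge0,\qquad\text{and}\qquad \sigma:=\sum_{j\ge1}\frac{s(j)}{j}<\infty .
\]
The \emph{$s$-value} of a subfamily is the average reward of an element. \uc{} is the case $s(2)=0$, where $\sigma=1$. All our proofs are written for general $s$.

\begin{theorem}\label{thm:4}
For every fixed reward sequence $s$, Theorems~\ref{thm:1}--\ref{thm:3} remain true when the second alternative is replaced by the statement that every subfamily has $s$-value at most $\sigma$ times the stated bound. In particular, approximating the maximum $s$-value within $(1-\eps)(\ln n)/\sigma$ is NP-hard.
\end{theorem}

Each of these bounds is matched by the sampling algorithm of Sec.~\ref{sec:algo}. The method is the standard one, and we include it to confirm the constants.

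\begin{theorem}\label{thm:algo}
For every reward sequence $s$ and $\eps>0$ there are a constant $C$ and randomized polynomial time algorithms whose outputs have expected $s$-value at least
\begin{enumerate}
\item[(i)] $(1-\eps)\sigma/(\ln\min\{n,k,B\}+C)$, on instances with $n$ elements, frequency at most $k$ and set size at most $B$;
\item[(ii)] $(1-\eps-2\eta)\sigma/(\ln(1+\eta k)+C)$, on instances with frequency at most $k$ and value at least $1-\eta$, for a given $\eta$.
\end{enumerate}
\end{theorem}

\subsection{Previous Related Work}

The logarithmic approximation goes back to the work of Chlamtac and Weinstein~\cite{CW} on radio networks. Instances on which every solution loses a logarithmic factor underlie the broadcast lower bound of Alon, Bar-Noy, Linial and Peleg~\cite{ABLP}. Besides the conditional result quoted above, \cite{DFHS} proved hardness factors of $\log^{c}n$ for some $c>0$ if NP lacks randomized subexponential time algorithms, and of $\log^{1/3-\eps}n$ if random 3SAT is hard to refute. To our knowledge, no $\Omega(\log n)$ bound was known even under the quasipolynomial time assumption of~\cite{GL}.

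For constant frequency $k$, Guruswami and Zhou~\cite{GZ} showed under the Unique Games Conjecture that value $1-k^{-\alpha}$ is hard to distinguish from value $O_\alpha(1/\log k)$. Guruswami and Lee~\cite{GL} proved that an $\Omega(\log k)$ factor is NP-hard. A proof of the Unique Games Conjecture has recently been announced~\cite{UGT}, and it would make the result of~\cite{GZ} unconditional. We do not use it. Neither of these two bounds identifies the leading constant, and neither allows $k$ to grow with $n$.

\subsection{Overview of Our Techniques}

{\bf Proof of Theorem~\ref{thm:1}.} We start from the test of Guruswami and Saket~\cite{GS} for learning an {\sf OR} from label proportions, which in turn builds on~\cite{KS}. It has a variable for every vertex-label pair of a \lc{} instance. The labels of a vertex $u$ are split at random into $J$ and its complement, and each part defines a set of variables on $t$ random neighbors of $u$. The intended solution meets just one of the two sets. The number $t$ is drawn from $T$ geometrically spaced scales. At nearly every scale, a cheating solution is then either too sparse to meet either set or so dense that it meets both. Geometric scales also appear in~\cite{ABLP,DFHS,GZ,GL}.

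The decoding step in~\cite{GS} guesses two among $2^{\Theta(T)}$ neighbors, so it needs \lc{} soundness $2^{-\Omega(T)}$. We want $T=\Theta(\log n)$ while using only inverse polylogarithmic soundness. We achieve this by applying the split and the scales to different objects.

The split is applied to \lc{} with no scales at all, and with a sparse $J$. It produces pairs $(P,Q)$ of sets of variables. The intended solution almost always meets $P$ once and avoids $Q$. In the NO case, any solution meets $P$ while avoiding $Q$ with probability at most a small $\delta$.

The scales are applied to $K$ copies of the variables. Each variable of each copy names a set of the coverage instance. An element is covered by $Q$ in a group of copies of random scale, and by $P$ in one copy from that group. In the NO case $P$ is then almost useless, and covering through $Q$ succeeds with probability about $1/\ln K$ whatever the \lc{} instance is. These two errors add, so we only need $\delta=o(1/\log K)$. Thus $K$ can be an arbitrarily large polynomial, which makes $n\le K^{1+\eps}$. To obtain the exact constant, we replace the count of bad scales in~\cite{GS} by a telescoping sum.

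\medskip\noindent
{\bf Proof of Theorem~\ref{thm:2}.} The same reduction is run on \lc{} instances whose degrees and alphabets are polylogarithmic in $B$.

\medskip\noindent
{\bf Proof of Theorem~\ref{thm:3}.} Now $J$ has density about $k^{-\alpha}$, and the size of $Q$ limits the number of copies we can afford. We build $Q$ from a sample of neighbors and use the \lc{} instances of Minzer and Zheng~\cite{MZ}, whose alphabet is almost as small as their soundness permits. This gives $|Q|\approx k^{\alpha}$ and leaves room for $K\approx k^{1-\alpha}$ copies.

\section{Preliminaries}

\subsection{Problem Definitions}

We write $\val(\mc I)$ for the value of an instance $\mc I$, and $\val_s(\mc I)$ for its maximum $s$-value. Note that $\val_s(\mc I)\ge\val(\mc I)$ and $\sigma\ge1$. Sets may be repeated; deleting repetitions changes neither optimum. We let $[b]=\{1,\dots,b\}$ and $H_b=\sum_{t=1}^b1/t$. Our reductions pass through the following intermediate object.

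\begin{definition}
A \emph{pair system} is a finite set $W$ with a list $(P_r,Q_r)_{r\in[R]}$ of pairs of disjoint subsets of $W$, where $P_r\cup Q_r\neq\emptyset$. With $r$ uniform in $[R]$, the system is
\begin{itemize}
\item \emph{$\eta$-complete} if some $X\subseteq W$ has $\Pr_r[\,|X\cap P_r|=1\text{ and }X\cap Q_r=\emptyset\,]\ge1-\eta$;
\item \emph{$\delta$-sound} if every $X\subseteq W$ has $\Pr_r[\,X\cap P_r\ne\emptyset\text{ and }X\cap Q_r=\emptyset\,]\le\delta$.
\end{itemize}
\end{definition}

\subsection{Label Cover}

\begin{definition}
A \lc{} instance $\mc L$ consists of a bipartite multigraph $(V,U,E)$ without isolated vertices, and a map $\pi_e:[M]\to[N]$ for each edge $e$. A labeling $\rho$ gives labels in $[M]$ to $V$ and labels in $[N]$ to $U$. It satisfies $e=(v,u)$ if $\pi_e(\rho(v))=\rho(u)$. The largest fraction of edges satisfied by a labeling is denoted $\val(\mc L)$.
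\end{definition}

We use three known hardness results.

\begin{theorem}\label{thm:lc}
Each of the following problems is NP-hard.
\begin{enumerate}
\item[(a)] \textnormal{\cite{DS}, building on~\cite{MR}.} For any constant $c>0$, given $\mc L$ with $|E|,M,N\le z$, distinguish $\val(\mc L)=1$ from $\val(\mc L)\le(\log z)^{-c}$.
\item[(b)] \textnormal{\cite{AS,ALMSS,Raz}, in the form used in~\cite{Feige}.} For an absolute constant $c_0\ge1$ and any constant $\xi\in(0,1/2]$, given $\mc L$ in which $M$, $N$ and all degrees are at most $\xi^{-c_0}$, distinguish $\val(\mc L)=1$ from $\val(\mc L)\le\xi$.
\item[(c)] \textnormal{\cite{MZ}.} For any $\gamma>0$, any sufficiently large integer $q$, and then any $\xi>0$, given $\mc L$ with $M,N\le q$, distinguish $\val(\mc L)\ge1-\xi$ from $\val(\mc L)\le q^{-(1-\gamma)}$.
\end{enumerate}
\end{theorem}

Part (c) for all large $q$ follows from the case of powers of two by decreasing $\gamma$. Some formulations allow edge weights or partial maps $\pi_e$. Weights can be rounded to multiplicities. To make the maps total, replace each edge by $T$ parallel edges that send its unmapped labels to $T$ different new labels. This raises the value by at most $1/T$, a loss which (a) and (c) absorb.

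\subsection{Tail Bound}

\begin{lemma}\label{lem:cheb}
Among $L\ge1$ pairwise independent events of probability $p>0$ each, the probability that none occurs is at most $1/(pL)$.
\end{lemma}
\begin{proof}
The number that occur has mean $pL$ and variance at most $pL$. Apply Chebyshev's inequality.
\end{proof}

\section{Hardness of Unique Coverage}\label{sec:main}

Fix a reward sequence $s$ for the rest of the paper. Theorem~\ref{thm:1} and its extension in Theorem~\ref{thm:4} follow from the next reduction.

\begin{theorem}\label{thm:red1}
For every $\eps>0$, an instance $\mc L$ from Theorem~\ref{thm:lc}(a) with $c=7$ can be mapped in polynomial time to an instance $\mc I$ with $n$ elements and at most $n$ sets such that:\\
\textnormal{YES Case:} if $\val(\mc L)=1$, then $\val(\mc I)\ge1-\eps$.\\
\textnormal{NO Case:} if $\val(\mc L)\le(\log z)^{-7}$, then $\val_s(\mc I)\le(1+\eps)\sigma/\ln n$.
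\end{theorem}

\subsection{Random Scales}

The two lemmas of this subsection are shared by all our reductions. Let $\gamma\in(0,1/2)$ be a small constant and let $b=\lceil e^{1/\gamma}\rceil$, so that $H_b-1\ge\ln b-1\ge(1-\gamma)\ln b$. For an integer $h\ge1$ put $\mc K=[b]^h$ and $K=b^h$.

\begin{lemma}\label{lem:scales}
In time $\mathrm{poly}(K)$ one can construct a list $A_1,\dots,A_D$ of nonempty subsets of $\mc K$, with $D=b!\,(H_b-1)\,hK$, such that every $Z\subseteq\mc K$ satisfies
\[
\E_{g\in[D]}\big[s(|A_g\cap Z|)\big]\le\frac{\sigma}{(1-\gamma)\ln K}.
\]
\end{lemma}

\begin{proof}
For each $\ell\in[h]$, $t\in\{2,\dots,b\}$, prefix $a\in[b]^{\ell-1}$ and $t$-element set $C\subseteq[b]$, list the set
\[
\{a\}\times C\times[b]^{h-\ell}
\]
exactly $b^{h-\ell+1}(t-1)!\,(b-t)!$ times. There are $K\,b!/t$ entries with parameters $(\ell,t)$, which gives the stated $D$. A uniform entry therefore has parameters $(\ell,t)$ with probability $1/(t\,h(H_b-1))$, and given these, $a$ and $C$ are uniform.

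We realize all the scales on one probability space. Let $\phi_1,\dots,\phi_h$ be independent uniform permutations of $[b]$. For $\ell\in[h]$ and $t\in[b]$ define
\[
A_{\ell,t}=\{\phi_1(1)\}\times\dots\times\{\phi_{\ell-1}(1)\}\times\phi_\ell([t])\times[b]^{h-\ell},
\qquad n_{\ell,t}=|A_{\ell,t}\cap Z|.
\]
For $t\ge2$, the set $A_{\ell,t}$ is distributed as a uniform entry with parameters $(\ell,t)$. Moreover, these sets form a chain:
\begin{equation}\label{eq:chain}
A_{h,1}\subseteq\dots\subseteq A_{h,b}=A_{h-1,1}\subseteq\dots\subseteq A_{h-1,b}=A_{h-2,1}\subseteq\dots\subseteq A_{1,b}.
\end{equation}
Fix $\ell$ and $t\ge2$, and condition on $A_{\ell,t}$. This fixes the set $\phi_\ell([t])$, and $\phi_\ell(t)$ is uniform within it. Hence $n_{\ell,t}-n_{\ell,t-1}$ has conditional expectation $n_{\ell,t}/t$. Let $f(0)=0$ and $f(j)=s(j)/j$ for $j\ge1$. Since $f$ is non-increasing on the positive integers,
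\[
\frac1t\,\E\big[s(n_{\ell,t})\big]
=\E\big[(n_{\ell,t}-n_{\ell,t-1})\,f(n_{\ell,t})\big]
\le\E\Bigg[\sum_{j=n_{\ell,t-1}+1}^{n_{\ell,t}}f(j)\Bigg].
\]
By~\eqref{eq:chain}, the ranges of summation for different pairs $(\ell,t)$ are disjoint. Summing over all pairs thus gives at most $\sum_{j\ge1}f(j)=\sigma$. Dividing by $h(H_b-1)\ge(1-\gamma)\ln K$ finishes the proof.
\end{proof}

Given a pair system, we define a coverage instance $\mc I$ as follows. Fix an arbitrary $a_g\in A_g$ for each $g\in[D]$. The elements are the pairs $(r,g)\in[R]\times[D]$. There is a set $S_{w,a}$ for each $(w,a)\in W\times\mc K$, and
\begin{equation}\label{eq:inst}
(r,g)\in S_{w,a}\quad\Longleftrightarrow\quad(w,a)\in\big(P_r\times\{a_g\}\big)\cup\big(Q_r\times A_g\big).
\end{equation}
Every element lies in some set. The frequency of $(r,g)$ is at most $|P_r\cup Q_r|\,K$, and the size of $S_{w,a}$ is at most $D\cdot|\{r:w\in P_r\cup Q_r\}|$.

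\begin{lemma}\label{lem:compose}
If the pair system is $\eta$-complete, then $\val(\mc I)\ge1-\eta$. If it is $\delta$-sound, then
\[
\val_s(\mc I)\le\frac{\sigma}{(1-\gamma)\ln K}+\delta .
\]
\end{lemma}

\begin{proof}
For the first claim, let $X$ witness completeness and select all $S_{w,a}$ with $w\in X$. The element $(r,g)$ is covered $|X\cap P_r|+|X\cap Q_r|\,|A_g|$ times. This equals $1$ for at least a $1-\eta$ fraction of $r$ and every $g$.

For the second claim, take any subfamily and define
\[
X_a=\{w\in W:S_{w,a}\text{ is selected}\},\qquad Z_r=\{a\in\mc K:X_a\cap Q_r\ne\emptyset\}.
\]
Consider an element $(r,g)$. If $A_g\cap Z_r\ne\emptyset$, it is covered at least $|A_g\cap Z_r|\ge1$ times, so its reward is at most $s(|A_g\cap Z_r|)$. Otherwise it is covered exactly $|X_{a_g}\cap P_r|$ times, and $X_{a_g}\cap Q_r=\emptyset$ because $a_g\in A_g$. In both cases its reward is at most
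\[
s(|A_g\cap Z_r|)+\mathbf 1\big[X_{a_g}\cap P_r\ne\emptyset\text{ and }X_{a_g}\cap Q_r=\emptyset\big].
\]
For each fixed $r$, Lemma~\ref{lem:scales} bounds the average of the first term over $g$. For each fixed $g$, soundness bounds the average of the second term over $r$ by $\delta$.
\end{proof}

\subsection{Hardness Reduction}\label{sec:pairs}

Let $\mc L$ be a \lc{} instance and let $\delta\le1/2$ be a power of $1/2$. Let $F$ be the least power of two that is at least $\max\{M,N,1/\delta\}$. Identify $[N]$ with a subset of the field $\F$ of order $F$, and fix any $I\subseteq\F$ with $|I|=\delta F$. The pair system has $W=V\times[M]$, and it lists the $R=|E|F^2$ equally likely outcomes of the following steps.
\begin{enumerate}
\item Choose a uniform edge $e=(v,u)$.
\item Choose uniform $\theta_1,\theta_2\in\F$ and let $J=\{j\in[N]:\theta_1j+\theta_2\in I\}$.
\item Let $Q=\{(v',i):\pi_{e'}(i)\in J\text{ for some edge }e'=(v',u)\}$.
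\item Let $P=(\{v\}\times[M])\setminus Q$, and output $(P,Q)$.
\end{enumerate}
The events $j\in J$ are pairwise independent and have probability $\delta$.

\begin{lemma}\label{lem:pairs}
If $\val(\mc L)=1$, this system is $\delta$-complete. If $\val(\mc L)\le\delta^3$, it is $2\delta$-sound.
\end{lemma}

We prove the two halves of the lemma below. For Theorem~\ref{thm:red1}, choose $\gamma$ so that $(1+4\gamma)/(1-\gamma)+\gamma\le1+\eps$. We may assume that $z$ exceeds any given constant. Let $\delta$ be the largest power of $1/2$ that is at most $(\log z)^{-2}$, so that $\delta\le\eps$ and $\delta^3\ge(\log z)^{-7}$. Let $h$ be the least integer with $K=b^h\ge z^{1/\gamma}$, and output the instance $\mc I$ given by~\eqref{eq:inst}.

Since $K\le bz^{1/\gamma}$, the reduction runs in polynomial time. As $F\le2z$, the number of elements is
\begin{equation}\label{eq:size}
n=RD\le4z^3\cdot b!\,(H_b-1)\,hK\le K^{1+4\gamma}
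\end{equation}
for large $z$. The number of sets is $|V|MK\le|E|FD\le n$.

\medskip\noindent
{\bf YES Case.} Let $\rho$ satisfy every edge and put $X=\{(v,\rho(v)):v\in V\}$. With probability $1-\delta$ we have $\rho(u)\notin J$. When this happens, every edge $e'=(v',u)$ has $\pi_{e'}(\rho(v'))=\rho(u)\notin J$. So $X\cap Q=\emptyset$, and consequently $X\cap P=\{(v,\rho(v))\}$. The system is thus $\delta$-complete, and Lemma~\ref{lem:compose} gives $\val(\mc I)\ge1-\delta\ge1-\eps$.

\subsection{NO Case}

Suppose that $\val(\mc L)\le\delta^3$ and fix $X\subseteq W$. Call $v\in V$ \emph{non-empty} if $(v,i)\in X$ for some $i$, and in that case fix one such label $i_v$. For $u\in U$ let
\[
\Lambda_u=\{\pi_{e'}(i):e'=(v',u)\in E,\ (v',i)\in X\}.
\]
If $X$ meets $P$, then $v$ is non-empty. If $X$ avoids $Q$, then $J\cap\Lambda_u=\emptyset$. We bound the probability that both happen by splitting on the size of $\Lambda_u$.

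\medskip\noindent
{\bf Case I: $|\Lambda_u|>\delta^{-2}$.} For each such edge, Lemma~\ref{lem:cheb} gives $\Pr[J\cap\Lambda_u=\emptyset]\le1/(\delta|\Lambda_u|)\le\delta$.

\medskip\noindent
{\bf Case II: $|\Lambda_u|\le\delta^{-2}$.} Let $\beta$ be the fraction of all edges $(v,u)$ that fall in this case and have $v$ non-empty. Give each non-empty $v$ the label $i_v$. Give each $u$ with $\Lambda_u\ne\emptyset$ a uniform label from $\Lambda_u$, and label the other vertices arbitrarily. An edge $e$ counted by $\beta$ has $\pi_e(i_v)\in\Lambda_u$, so it is satisfied with probability at least $\delta^2$. Hence $\beta\delta^2\le\val(\mc L)\le\delta^3$, that is, $\beta\le\delta$.

\medskip
Together the two cases contribute at most $2\delta$, which completes the proof of Lemma~\ref{lem:pairs}. By Lemma~\ref{lem:compose} and~\eqref{eq:size},
\[
\val_s(\mc I)\le\frac{(1+4\gamma)\sigma}{(1-\gamma)\ln n}+2\delta .
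\]
Since $\ln n=O(\log z)$ and $\delta\le(\log z)^{-2}$, we have $2\delta\le\gamma\sigma/\ln n$ for large $z$. The choice of $\gamma$ now proves Theorem~\ref{thm:red1}.

\section{Hardness with Bounded Set Sizes and Frequencies}\label{sec:bounded}

The following gives Theorem~\ref{thm:2} and its extension in Theorem~\ref{thm:4}.

\begin{theorem}
For every $\eps>0$ and all sufficiently large $B$ there are $\xi>0$ and a polynomial time reduction from instances $\mc L$ of Theorem~\ref{thm:lc}(b) to instances $\mc I$ with set sizes and frequencies at most $B$ such that:\\
\textnormal{YES Case:} if $\val(\mc L)=1$, then $\val(\mc I)\ge1-\eps$.\\
\textnormal{NO Case:} if $\val(\mc L)\le\xi$, then $\val_s(\mc I)\le(1+\eps)\sigma/\ln B$.
\end{theorem}

\begin{proof}
Choose $\gamma$ with $(1-\gamma)^{-2}<1+\eps$. Let $\delta$ be the largest power of $1/2$ that is at most $(\log B)^{-2}$, and put $\xi=\delta^3$. The degrees and alphabet sizes of $\mc L$ are at most $\Delta:=\xi^{-c_0}=(\log B)^{O(1)}$. Build the pair system of Sec.~\ref{sec:pairs}, for which $F\le2\Delta$. Apply~\eqref{eq:inst} with the largest $h$ such that $K\le B^{1-\gamma}$.

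A pair generated from an edge $(v,u)$ involves only points $(v',i)$ with $v'$ adjacent to $u$. So $|P_r\cup Q_r|\le\Delta^2$, and each $w\in W$ occurs in at most $\Delta^2F^2$ pairs. Frequencies are therefore at most $\Delta^2K$, and set sizes at most $\Delta^2F^2D$. Both bounds are $B^{1-\gamma}(\log B)^{O(1)}\le B$ for large $B$.

By Lemmas~\ref{lem:compose} and~\ref{lem:pairs}, in the YES case $\val(\mc I)\ge1-\delta\ge1-\eps$. In the NO case, using $K\ge B^{1-\gamma}/b$,
\[
\val_s(\mc I)\le\frac{\sigma}{(1-\gamma)\big((1-\gamma)\ln B-\ln b\big)}+2\delta\le\frac{(1+\eps)\sigma}{\ln B}
\]
for large $B$.
\end{proof}

\section{Hardness of Almost Satisfiable Instances}\label{sec:almost}

We now prove Theorem~\ref{thm:3} and the remaining part of Theorem~\ref{thm:4}.

\begin{theorem}\label{thm:red3}
For every $\alpha\in(0,1)$, $\eps>0$ and all sufficiently large $k$, there are parameters $\gamma,q,\xi$ and a polynomial time reduction from instances $\mc L$ of Theorem~\ref{thm:lc}(c) to instances $\mc I$ of frequency at most $k$ such that:\\
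\textnormal{YES Case:} if $\val(\mc L)\ge1-\xi$, then $\val(\mc I)\ge1-k^{-\alpha}$.\\
\textnormal{NO Case:} if $\val(\mc L)\le q^{-(1-\gamma)}$, then $\val_s(\mc I)\le\frac{(1+\eps)\sigma}{(1-\alpha)\ln k}$.
\end{theorem}

\subsection{Hardness Reduction}

Choose $\gamma$ so small that $1-\gamma-\alpha>(1-\alpha)/(1+\eps)$, and set
\[
p=\frac1{\lceil3k^\alpha\rceil},\quad
\delta=\frac1{\lceil\ln^2k\rceil},\quad
L=\frac1{p\delta},\quad
t=\frac L\delta,\quad
q=\big\lceil t^{1/(1-\gamma)}\big\rceil,\quad
\xi=\frac p{t+1}.
\]
Here $L$ and $t$ are integers, and $p\le\delta$ for large $k$. In the NO case $\val(\mc L)\le1/t$. Again let $W=V\times[M]$. A random pair is generated as follows.
\begin{enumerate}
\item Choose a uniform edge $e_0=(v_0,u)$. Then choose $t$ independent uniform edges $e_j=(v_j,u)$, $j\in[t]$, incident to $u$.
\item Put each label of $[N]$ into $J$ independently with probability $p$.
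\item Let $Q'=\{(v_j,i):j\in[t],\ \pi_{e_j}(i)\in J\}$. Set $Q=Q'$ if $|Q'|\le q/\delta^3$, and $Q=\emptyset$ otherwise.
\item Let $P=(\{v_0\}\times[M])\setminus Q$, and output $(P,Q)$.
\end{enumerate}
Each $e_j$ is uniform in $E$. Given $u$, the edges $e_0,\dots,e_t$ are independent and identically distributed.

The experiment has $m_0\le|E|^{t+1}2^N$ outcomes, which is polynomial because $t$ and $N$ are constants. We turn it into a pair system by listing each outcome of probability $\mu$ exactly $\lceil\mu m_0/p\rceil$ times. The list has length at least $m_0/p$, so this increases the probability of any event by at most $p$.

Every pair has $|P\cup Q|\le2q/\delta^3$. Let $\mc I$ be given by~\eqref{eq:inst}, with the largest $h$ such that $K\le k\delta^3/(2q)$. Its frequency is at most $k$. Since $q=k^{\alpha/(1-\gamma)+o(1)}$ as $k\to\infty$,
\begin{equation}\label{eq:K}
(1-\gamma)\ln K=(1-\gamma-\alpha-o(1))\ln k .
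\end{equation}

\medskip\noindent
{\bf YES Case.} Let $\rho$ satisfy at least a $1-\xi$ fraction of the edges, and put $X=\{(v,\rho(v)):v\in V\}$. Except with probability $(t+1)\xi+p=2p$, all of $e_0,\dots,e_t$ are satisfied and $\rho(u)\notin J$. Then $X\cap Q'=\emptyset$, so $X$ avoids $Q$ and meets $P$ exactly once. The pair system is thus $3p$-complete, and Lemma~\ref{lem:compose} gives $\val(\mc I)\ge1-3p\ge1-k^{-\alpha}$.

\subsection{NO Case}

Fix $X\subseteq W$, and define non-empty vertices and their labels $i_v$ as in Sec.~\ref{sec:main}. For $0\le j\le t$, let $y_j=\pi_{e_j}(i_{v_j})$ if $v_j$ is non-empty, and $y_j=\bot$ otherwise. Put $\Lambda=\{y_1,\dots,y_t\}\setminus\{\bot\}$.

Suppose that $X$ meets $P$ and avoids $Q$. Then $y_0\ne\bot$, and either $|Q'|>q/\delta^3$ or $J\cap\Lambda=\emptyset$. So one of the following four events occurs. We show that each has probability at most $\delta$.

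\medskip\noindent
{\bf Case I: $|Q'|>q/\delta^3$.} We have $\E|Q'|\le ptq=q/\delta^2$, and Markov's inequality applies.

\medskip\noindent
{\bf Case II: $|\Lambda|\ge L$ and $J\cap\Lambda=\emptyset$.} The set $J$ is independent of $\Lambda$, so Lemma~\ref{lem:cheb} bounds the probability by $1/(pL)=\delta$.

\medskip\noindent
{\bf Case III: $|\Lambda|<L$ and $y_0\notin\Lambda\cup\{\bot\}$.} Call an index $j\in\{0,\dots,t\}$ \emph{isolated} if $y_j\ne\bot$, the label $y_j$ appears only once in $y_0,\dots,y_t$, and this sequence contains at most $L$ distinct labels other than $\bot$. In the present case index $0$ is isolated. There are never more than $L$ isolated indices, and the sequence is exchangeable. So the probability is at most $L/(t+1)\le\delta$.

\medskip\noindent
{\bf Case IV: $|\Lambda|<L$ and $y_0\in\Lambda$.} Let $\beta$ be the probability of this event. Give each non-empty $v$ the label $i_v$. For each $u$, sample $t$ incident edges as in Step~1, form their set $\Lambda$, and give $u$ a uniform label from $\Lambda$ if $\Lambda\neq\emptyset$. Label the other vertices arbitrarily. A uniform edge $e_0$ is then satisfied with probability at least $\beta/L$. Hence $\beta\le L\cdot\val(\mc L)\le L/t=\delta$.

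\medskip
Including the rounding error $p\le\delta$, the pair system is $5\delta$-sound. Lemma~\ref{lem:compose} and~\eqref{eq:K} give
\[
\val_s(\mc I)\le\frac{\sigma}{(1-\gamma-\alpha-o(1))\ln k}+\frac5{\ln^2k}\le\frac{(1+\eps)\sigma}{(1-\alpha)\ln k}
\]
for large $k$. This proves Theorem~\ref{thm:red3}.

\section{Approximating Unique Coverage}\label{sec:algo}

Both parts of Theorem~\ref{thm:algo} come from one rounding procedure. Given weights $x_S\ge0$ on the sets, define the \emph{load} of an element $\omega$ to be $y_\omega=\sum_{S\ni\omega}x_S$.

\begin{lemma}\label{lem:round}
For every $\eps>0$ there is a constant $c\ge2$, depending only on $s$ and $\eps$, with the following property. Given weights $x$ and $\lambda\ge1$, draw $\tau\in[1/(c\lambda),c]$ with density proportional to $1/\tau$. Then select each set $S$ independently with probability $1-e^{-\tau x_S}$. Every element whose load is in $[1/2,\lambda]$ has expected reward at least $(1-\eps)\sigma/\ln(c^2\lambda)$.
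\end{lemma}

\begin{proof}
Let $G(\mu)=\sum_{j\ge1}s(j)e^{-\mu}\mu^j/j!$ be the expectation of $s$ at a Poisson variable of mean $\mu$. Integrating term by term gives $\int_0^\infty G(\mu)\,d\mu/\mu=\sigma$. Choose $c$ so that the integral over $[1/c,c/2]$ is at least $(1-\eps)\sigma$.

Given $\tau$, the selection can be made by drawing independent Poisson variables $N_S$ of mean $\tau x_S$ and keeping the sets with $N_S\ge1$. The number of selected sets containing $\omega$ is at most $\sum_{S\ni\omega}N_S$, and it is zero only if this sum is zero. As $s$ is non-increasing on the positive integers, the expected reward of $\omega$ given $\tau$ is at least $G(\tau y_\omega)$. Averaging over $\tau$ gives at least
\[
\frac1{\ln(c^2\lambda)}\int_{y_\omega/(c\lambda)}^{cy_\omega}G(\mu)\,\frac{d\mu}\mu .
\]
For $y_\omega\in[1/2,\lambda]$, the range of integration contains $[1/c,c/2]$.
\end{proof}

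It remains to choose weights that put most loads in $[1/2,\lambda]$.
\begin{enumerate}
\item[(i)] For each element pick one set containing it. Give the picked sets weight $1$ and all others weight $0$. At most $n$ sets are picked, so every load lies between $1$ and $\min\{n,k\}$. The loads also sum to at most $nB$, so at most an $\eps$ fraction of them exceed $B/\eps$. Take $\lambda=\min\{n,k,B\}/\eps$.

\item[(ii)] Use linear programming to find $x_S\ge0$ and $d_\omega\ge0$ such that
\[
y_\omega+d_\omega\ge1\ \text{ for all }\omega,\qquad
\sum_\omega d_\omega\le\eta n,\qquad
\sum_\omega y_\omega\le(1+\eta k)n .
\]
The program is feasible: let $x$ indicate a subfamily of value at least $1-\eta$, and let $d$ indicate the elements that it does not cover exactly once. In any solution, at most $2\eta n$ loads are below $1/2$, and at most $\eps n$ loads exceed $\lambda:=(1+\eta k)/\eps$.
\end{enumerate}
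In each case Lemma~\ref{lem:round} gives the bound of Theorem~\ref{thm:algo} with $C=\ln(c^2/\eps)$ and with $2\eps$ in place of $\eps$. Rescaling $\eps$, which also absorbs the error from sampling with finite precision, completes the proof.

\begin{thebibliography}{99}

\bibitem{ABLP} N.~Alon, A.~Bar-Noy, N.~Linial, and D.~Peleg. A lower bound for radio broadcast. \emph{J. Comput. Syst. Sci.}, 43(2), 1991.

\bibitem{ALMSS} S.~Arora, C.~Lund, R.~Motwani, M.~Sudan, and M.~Szegedy. Proof verification and the hardness of approximation problems. \emph{J. ACM}, 45(3), 1998.

\bibitem{AS} S.~Arora and S.~Safra. Probabilistic checking of proofs: a new characterization of NP. \emph{J. ACM}, 45(1), 1998.

\bibitem{CW} I.~Chlamtac and O.~Weinstein. The wave expansion approach to broadcasting in multihop radio networks. \emph{IEEE Trans. Commun.}, 39(3), 1991.

\bibitem{DFHS} E.~D. Demaine, U.~Feige, M.~Hajiaghayi, and M.~R. Salavatipour. Combination can be hard: approximability of the unique coverage problem. \emph{SIAM J. Comput.}, 38(4), 2008. Preliminary version in SODA 2006.

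\bibitem{DS} I.~Dinur and D.~Steurer. Analytical approach to parallel repetition. In \emph{STOC}, 2014. arXiv:1305.1979.

\bibitem{Feige} U.~Feige. A threshold of $\ln n$ for approximating set cover. \emph{J. ACM}, 45(4), 1998.

\bibitem{GL} V.~Guruswami and E.~Lee. Nearly optimal NP-hardness of unique coverage. \emph{SIAM J. Comput.}, 46(3), 2017. Preliminary version in SODA 2016.

\bibitem{GS} V.~Guruswami and R.~Saket. Hardness of learning Boolean functions from label proportions. In \emph{FSTTCS}, 2023. Full version on arXiv, March 2024.

\bibitem{GT} V.~Guruswami and L.~Trevisan. The complexity of making unique choices: approximating 1-in-$k$ SAT. In \emph{APPROX}, 2005.

\bibitem{GZ} V.~Guruswami and Y.~Zhou. Tight bounds on the approximability of almost-satisfiable Horn SAT and exact hitting set. \emph{Theory of Computing}, 8, 2012.

\bibitem{KS} S.~Khot and R.~Saket. Hardness of minimizing and learning DNF expressions. In \emph{FOCS}, 2008.

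\bibitem{MZ} D.~Minzer and K.~Z. Zheng. Near optimal alphabet-soundness tradeoff PCPs. In \emph{STOC}, 2024.

\bibitem{MR} D.~Moshkovitz and R.~Raz. Two-query PCP with subconstant error. \emph{J. ACM}, 57(5), 2010.

\bibitem{UGT} OpenAI. The Unique Games Theorem. Preprint, github.com/openai/math, September 2026.

\bibitem{Raz} R.~Raz. A parallel repetition theorem. \emph{SIAM J. Comput.}, 27(3), 1998.

\end{thebibliography}

\end{document}
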